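\documentclass[11pt]{amsart}
\usepackage{amssymb,longtable}
\usepackage[colorlinks=true]{hyperref}
\usepackage[letterpaper,margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{theoremintr}{Theorem}
\renewcommand{\thetheoremintr}{\Alph{theoremintr}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remarkintr}[theoremintr]{Remark}
\newcommand{\sph}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\GW}{\mathrm{GW}}
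\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MSL}{\mathrm{MSL}}
\newcommand{\MG}{\mathrm{M}G}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\Cyc}{\mathrm{Cyc}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Spec}{\operatorname{Spec}}

\title[The algebraic Pontryagin--Thom theorem]{The Pontryagin--Thom theorem for framed and special linear algebraic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The twisted stable motivic cohomotopy of a smooth quasi-projective variety $X$ is identified with a cobordism group of framed derived schemes that are projective and quasi-smooth over $X$. The identification is integral in characteristic zero and holds after inverting the characteristic otherwise. In particular, $\pi_{2n,n}(\sph)$ is the cobordism group of framed projective derived schemes of dimension $n$, and over $\C$ this group is the classical stable stem $\pi^s_{2n}$. We deduce that $\MSL^{2*,*}(X)$ is the cobordism ring of derived Calabi--Yau schemes over $X$. The proof of the comparison uses no computation of coefficients beyond degree zero. Its main component is a theorem on extending framings across a divisor after extra sheets have been added.
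\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Pontryagin \cite{Pon} identified the stable homotopy groups of spheres with the cobordism groups of closed framed manifolds, and Thom \cite{Thom} did the same for other tangential structures. Their argument does not require knowing either side. A map from a sphere to a Thom space is made transverse to the zero section, and the preimage is a closed manifold because the sphere is compact.

In algebraic geometry these two steps conflict. One can hope to represent motivic homotopy classes by morphisms when the source is affine, but then the preimages are not proper. Projective sources give proper preimages, but admit too few morphisms. Accordingly, Levine's isomorphism \cite{Lev} between the Levine--Morel cobordism \cite{LM} and $\MGL^{2*,*}$ in characteristic zero rests on the Hopkins--Morel theorem \cite{Hoy15} and on computations of both coefficient rings.

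For the special linear cobordism spectrum $\MSL$ of Panin and Walter \cite{PW}, the geometric diagonal $\pi_{2*,*}(\MSL)$ was computed by Zolotarev \cite{Zol}. He notes the a posteriori nature of Levine's comparison and studies which classes come from varieties. Building on \cite{LYZ}, he shows that over an infinite field smooth projective Calabi--Yau varieties generate the plus part of this ring once $2$ and the characteristic are inverted. He also determines the classes in dimension at most two, and observes that an elliptic curve gives a nonzero element of $\pi_{2,1}(\sph)$. The computational side has since been developed in \cite{NRZ,NZ}, and the Hopkins--Morel theorem is now known integrally \cite{BHop}. These methods do not describe $\MSL^{2*,*}(X)$ geometrically for a general $X$. They cannot be applied to the sphere spectrum $\sph$, whose coefficients are unknown. The aim of this paper is a Pontryagin--Thom theorem that covers both cases.

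The closest geometric results are the following. The theory of framed correspondences \cite{GP,EHK1} describes the infinite loop spaces of Thom spectra of rank $n\geq0$ by \emph{finite} quasi-smooth derived schemes of dimension $-n$ \cite{EHK3}. This description holds after motivic localization, and it does not involve cycles of positive dimension. Asok and Fasel \cite{AF} relate the cohomotopy of affine varieties to ideals with trivialized conormal module. Cobordism theories of projective derived schemes without a tangential structure were constructed by Lowrey--Sch\"urg \cite{LS} and Annala \cite{Ann}. We know of no earlier result that represents all of $\pi_{2*,*}(\sph)$ by proper schemes of any kind.

\subsection{Overview of results}
Let $k$ be a field of exponential characteristic $e$. Let $X$ be a smooth quasi-projective $k$-scheme with a virtual vector bundle $\xi$. A \emph{framed cycle of type $\xi$} is a projective quasi-smooth morphism $f\colon Z\to X$ of derived schemes together with a trivialization of $T_f+f^*\xi$ in the K-theory space of $Z$. For an \emph{$\SL$-cycle} only the rank and the determinant are trivialized, and for a \emph{$\GL$-cycle} only the rank.

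For $G\in\{\fr,\SL,\GL\}$, the cobordism group $\Omega^G(X,\xi)$ is generated by such cycles. The relations are those forced by homotopy invariance for affine bundles and by the existence of pushforwards; see Definition \ref{def:omega}. Put $\mathrm{M}\fr=\sph$, and write $\MG(X,\xi)$ for the cohomology of $X$ twisted by $\xi$, so that $\MG(X,n)=\MG^{2n,n}(X)$. Fundamental classes define the Pontryagin--Thom homomorphism $\PT$.

\begin{theoremintr}[Theorems \ref{thm:inj}, \ref{thm:surj} and \ref{thm:SL}]\label{thm:A}
For $G\in\{\fr,\SL,\GL\}$, the homomorphism
\[\PT\colon\Omega^G(X,\xi)\to\MG(X,\xi)\]
is injective, and it becomes bijective after inverting $e$.
\end{theoremintr}

The main part of the theorem is the surjectivity for $G=\fr$. We write $\Omega^G_n(k)=\Omega^G(\Spec k,-n)$ for the cobordism group of projective derived schemes of virtual dimension $n$. Thus $\Omega^\fr_n(k)[1/e]\cong\pi_{2n,n}(\sph)[1/e]$. Over the complex numbers this gives an algebraic form of Pontryagin's theorem.

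\begin{theoremintr}[Theorem \ref{thm:stems}]
Betti realization induces an isomorphism $\Omega^\fr_n(\C)\cong\pi^s_{2n}$ for $n\geq0$. For $n>0$, every element of $\pi^s_{2n}$ is the class of a framed projective derived $\C$-scheme of virtual dimension $n$.
\end{theoremintr}

\begin{remarkintr}
\begin{enumerate}
\item For $G=\SL$, Theorem \ref{thm:A} presents $\MSL^{2n,n}(X)[1/e]$ by projective quasi-smooth morphisms $Z\to X$ of virtual codimension $n$ with trivialized relative canonical bundle. In particular, over a field the ring computed in \cite[Theorem D]{Zol} is the cobordism ring of derived Calabi--Yau schemes. This includes its $2$-torsion and the part coming from the Witt ring.
\item For $i\leq2j$ the group $\pi_{i,j}(\sph)$ is a direct summand of $\sph(\mathbb G_m^{2j-i},j-i)$. After inverting $e$, its elements are therefore represented by framed projective families over a torus.
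\item We do not claim that smooth cycles suffice. By Yau's theorem, a smooth framed projective variety over $\C$ is an \'etale quotient of an abelian variety. We also do not know whether relation (R3) of Definition \ref{def:omega} follows from the other two. The surjectivity of $\PT$ does not depend on the choice of relations.
\end{enumerate}
\end{remarkintr}

Let us describe the proof of surjectivity. After a suspension, a class on $X$ is represented by a framed cycle on an affine bundle $P^\circ\to X$ with affine total space. We want to integrate this cycle against a compactly supported class of fiber degree $\pm1$. For a suitable $P^\circ$, such a class is the difference of two rulings of a quadric that agree at infinity. The difficulty is that the framing need not extend to any compactification of the cycle.

We show that it does extend after the cycle is thickened and extra sheets are glued to it. Moreover, the gluing can be kept within the reduced boundary (Theorem \ref{thm:ext}). This bound allows us to exchange the two rulings on the main sheet alone. When the two resulting intersections are subtracted, the extra sheets cancel (Proposition \ref{prop:swap}).

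Several ingredients are classical. Extension up to a direct summand is modeled on Thomason--Trobaugh \cite{TT}. The thickenings come from the arguments of Adams \cite{Adams} and Quillen \cite{Qui} for the Adams conjecture. The root covers are those of Bloch--Gieseker \cite{BG}. The use of flags to split a bundle together with its negative follows Ray \cite{Ray}. The proof of injectivity uses the modified diagonal of Gross--Schoen \cite{GS}.

\subsection{Organization}
In Section \ref{sec:2} we define the cobordism groups and prove a transversality statement for affine varieties. Section \ref{sec:3} proves injectivity in the framed case. Section \ref{sec:4} contains the extension theorem for framings, and Section \ref{sec:5} deduces surjectivity. In Section \ref{sec:6} we treat $\MSL$, $\MGL$ and the classical stable stems.

\subsection{Table of notation}
Derived schemes are quasi-projective over $k$. Fiber products and zero loci are derived unless stated otherwise. Pullbacks of bundles, sections and K-theory classes are often left implicit.
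\begin{longtable}{p{3cm}|l}
$k$, $e$ & a field and its exponential characteristic\\
variety & smooth quasi-projective $k$-scheme\\
affine bundle & torsor under a vector bundle\\
$\PP(F)$ & bundle of lines in a vector bundle $F$\\
$o$ & the point $(1:\dots:1)\in\PP^N$\\
$E$ & a fixed elliptic curve over $k$ with trivialized tangent bundle\\
$\K(X)$, $T_f$ & K-theory space of $X$, tangent complex of a morphism $f$\\
$\mathbf H(X)$, $\SH(X)$ & motivic spaces and motivic spectra over $X$\\
$\Th(V)$, $\T^n$ & $V/(V\setminus0)$ and $\Th(\OO^n)$\\
$\GW(k)$, $\langle\lambda\rangle$ & Grothendieck--Witt ring, rank one form\\
\end{longtable}

\section{Cycles and cobordism}\label{sec:2}
In this section we recall Gysin maps and define the cobordism groups, see Definition \ref{def:omega}. We then show that on an affine variety every unstable class comes from a cycle, see Proposition \ref{prop:trans}.

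\subsection{Recollection on Gysin maps}
For a derived scheme $X$, a point $\xi\in\K(X)$ has an invertible Thom spectrum $\Th(\xi)\in\SH(X)$, and a path in $\K(X)$ gives an equivalence of Thom spectra \cite[\S16]{BH}. For $\EE\in\SH(k)$ we put
\[\EE(X,\xi)=[\sph_X,\EE\wedge\Th(\xi)]_{\SH(X)}.\]
Pullback to an affine bundle is bijective on these groups. By Jouanolou's trick, every variety carries an affine bundle with affine total space. We use the following facts.
\begin{itemize}
\item[(G1)] A projective quasi-smooth morphism $f\colon Z\to X$ has a trace $f_*\Th(T_f)\to\sph_X$, compatible with composition and with arbitrary base change \cite{DJK}, \cite[\S3]{Khan}. It induces Gysin maps $f_*\colon\EE(Z,T_f+\xi)\to\EE(X,\xi)$ satisfying the projection formula.
\item[(G2)] For a closed embedding of varieties, the trace is given by the Morel--Voevodsky purity equivalence \cite{DJK}.
\item[(G3)] For a variety $Y$ and $\beta\in\K(Y)$, let $\Th_Y(\beta)\in\SH(k)$ be the Thom spectrum and $t_Y\in\Th_Y(\beta)(Y,-\beta)$ the tautological class. If $Y$ is projective, then
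\[\EE(X\times Y,\xi+\beta+T_Y)\to(\EE\wedge\Th_Y(\beta))(X,\xi),\qquad b\mapsto\mathrm{pr}_*(b\cdot t_Y),\]
is bijective (Atiyah duality \cite{Ayoub,CD}). By the projection formula, it takes Gysin maps in the variable $Y$ to the induced maps of Thom spectra.
\item[(G4)] One has $\sph(\Spec k,0)=\GW(k)$ \cite{Mor}. If $Z$ is finite \'etale over $k$ and $T_Z=0$ is trivialized by the loop $a\in\K_1(Z)=\OO(Z)^\times$, then the Gysin image of $1$ is the trace form $\mathrm{Tr}_{Z/k}\langle a\rangle$ \cite{Hoy14}.
\end{itemize}

On a connected variety, every $\xi$ is equivalent to $V-n$ for a vector bundle $V$ and an integer $n\geq0$. Indeed, for a globally generated line bundle $A$ we have $-[A^{-1}]=[\OO^r/A^{-1}]-r$, and every vector bundle is a quotient of a sum of such $A^{-1}$.

\subsection{The cobordism groups}
A \emph{$G$-cycle of type $\xi$} on a derived scheme $X$ is a projective quasi-smooth morphism $f\colon Z\to X$ such that $T_f+\xi$ has rank zero, equipped with
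\begin{itemize}
\item a path $T_f+\xi\simeq0$ in $\K(Z)$, if $G=\fr$;
\item a trivialization of $\det(T_f+\xi)$, if $G=\SL$;
\item no further structure, if $G=\GL$.
\end{itemize}
The structure gives a Thom isomorphism $\MG(Z,0)\cong\MG(Z,T_f+\xi)$ \cite[\S16]{BH}. We put $[Z]=f_*(1)\in\MG(X,\xi)$. A cycle is \emph{closed} if $f$ is a closed immersion.

Let $\Cyc^G(X,\xi)$ be the group completion, under disjoint union, of the set of cycles up to equivalence and homotopy of the structure. Cycles can be pulled back, and the fiber product of cycles of types $\xi$ and $\xi'$ has type $\xi+\xi'$. If $g\colon X'\to X$ is projective and quasi-smooth, then composition with $g$ defines $g_*\colon\Cyc^G(X',T_g+\xi)\to\Cyc^G(X,\xi)$. By (G1), these operations are compatible with $Z\mapsto[Z]$.

\begin{definition}\label{def:omega}
Let $\Rel^G(X,\xi)\subset\Cyc^G(X,\xi)$ be the smallest family of subgroups, indexed by varieties $X$ and points $\xi\in\K(X)$, with the following properties.
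\begin{itemize}
\item[(R1)] If $C$ is a cycle of type $\xi$ on $X\times\A^1$, then $C|_0-C|_1\in\Rel^G(X,\xi)$.
\item[(R2)] The family is stable under pushforward along projective morphisms of varieties.
\item[(R3)] An element lies in $\Rel^G$ if its pullback to some affine bundle does.
\end{itemize}
Put $\Omega^G(X,\xi)=\Cyc^G(X,\xi)/\Rel^G(X,\xi)$.
\end{definition}

Condition (R3) is the injectivity half of the extended homotopy axiom of \cite{LM}. The kernels of $Z\mapsto[Z]$ satisfy (R1)--(R3), so we obtain $\PT\colon\Omega^G(X,\xi)\to\MG(X,\xi)$. Note that $\Omega^\SL(X,\xi)$ depends only on the rank and the determinant of $\xi$, and $\Omega^\GL(X,\xi)$ only on the rank.

A class in $\sph(X,\xi)$ is called \emph{geometric} if it lies in the image of $\PT$. Geometric classes are stable under sums, products, pullbacks and projective pushforwards. By (G4), all elements of $\GW(k)$ are geometric.

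\subsection{Transversality on affine varieties}
Let $V$ be a vector bundle on a variety $U$. An \emph{equation} with values in $V$ is a section $v$ of $V$ over an open subset $U'\subset U$ whose zero set is closed in $U$. Its zero locus $Z(v)$ is a closed framed cycle of type $V$. Its \emph{collapse class} is the morphism
\[U\to U/(U\setminus Z(v))\simeq U'/(U'\setminus Z(v))\xrightarrow{v}\Th(V)\]
in $\mathbf H(U)$. By (G1) and (G2), the stabilization of the collapse class is $[Z(v)]$.

Consider the quadric bundle
\[Q(V)=\{(v,y,z)\in V\oplus V^\vee\oplus\OO\mid y(v)=z(1-z)\}.\]
A section $(v,y,z)$ of $Q(V)$ gives the equation $v|_{\{z\neq1\}}$. For trivial $V$, the following argument appears in \cite{AF}.

\begin{proposition}\label{prop:trans}
Suppose that $U$ is affine and that $V$ has rank $r\geq2$.
\begin{enumerate}
\item Every morphism $U\to\Th(V)$ in $\mathbf H(U)$ is the collapse class of a section of $Q(V)$.
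\item If two equations $v_0,v_1$ have the same collapse class, then $Z(v_0)-Z(v_1)\in\Rel^\fr(U,V)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The complement of $\{v=0,\,z=0\}$ in $Q(\OO^r)$ is $\A^1$-contractible \cite{ADF}. Hence the universal collapse map $Q(V)\to\Th(V)$ is an equivalence in $\mathbf H(U)$, as can be checked locally on $U$.

The quadric $Q(\OO^r)$ is the Nisnevich quotient $\SO_{2r+1}/\SO_{2r}$ \cite{AHW2,Asok}. Therefore $Q(V)$ is the fiber of $\mathrm B_{\mathrm{Nis}}\SO_{2r}\to\mathrm B_{\mathrm{Nis}}\SO_{2r+1}$ over the torsor induced from $V$. Both of these are Nisnevich sheaves whose $\pi_0$ is $\A^1$-invariant on smooth affine $k$-schemes \cite{AHW2,AHW3}. By \cite[\S2.2]{AHW2}, such a fiber is $\A^1$-naive. In particular, every morphism $U\to Q(V)$ in $\mathbf H(U)$ comes from a section, which is unique up to a chain of $\A^1$-homotopies. This proves (1). By (R1), it also proves (2) for equations that come from sections.

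Now let $v$ be any equation, defined on $U'$. Choose $f\in\OO(U)$ that equals $1$ on the zero set of $v$ and vanishes outside $U'$. For large $n$, the section $f^nv$ extends from $U_f$ to a section $v'$ over $U$. Restricted to the locus where the first factor is invertible, $(1-t+tf^n)v$ is an equation on $U\times\A^1$. It connects $v$ with $v'|_{U_f}$. The zero set of $v$ is open and closed in the classical zero scheme of $v'$. Lift the idempotent that vanishes exactly there to $z\in\OO(U)$. Then $z(1-z)=y(v')$ for some $y$. Up to shrinking the domain, the section $(v',y,z)$ gives the equation $v'|_{U_f}$.
\end{proof}

\section{Injectivity of the Pontryagin--Thom map}\label{sec:3}
In this section we reduce injectivity to the case of closed cycles on affine varieties, and we settle that case for $G=\fr$, see Theorem \ref{thm:inj}.

\begin{lemma}\label{lem:reduce}
Suppose that $C_0-C_1\in\Rel^G$ whenever $C_0,C_1$ are closed $G$-cycles of the same type on an affine variety and $[C_0]=[C_1]$. Then $\PT$ is injective on all groups $\Omega^G(X,\xi)$.
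\end{lemma}
\begin{proof}
Let $z\in\Cyc^G(X,\xi)$ have class zero. Write $z=\mathrm{pr}_*z'$, where $z'$ is a difference of closed cycles on $X\times\PP^N$. Put $Y=(\PP^N)^{N+1}$. For $I\subset\{0,\dots,N\}$, let $\Delta_I\colon\PP^N\to Y$ be the identity on the factors in $I$ and the constant map $\epsilon$ with value $o$ on the others.

We claim that $\sum_I(-1)^{|I|}\Delta_I$ is zero as a map $\Sigma^\infty_+\PP^N\to\Sigma^\infty_+Y$. Up to sign, it is the diagonal followed by $(1-\epsilon)^{\wedge(N+1)}$. Each standard chart $U_i$ is contractible and contains $o$, so $1-\epsilon$ factors through $\Sigma^\infty\PP^N/U_i$. The diagonal map to $\bigwedge_i\PP^N/U_i$ is zero because the charts cover $\PP^N$. This proves the claim.

Put $z''=\sum_{I\neq\emptyset}(-1)^{|I|-1}\Delta_{I*}z'$. This is a combination of closed cycles on $X\times Y$, and its pushforward to $X$ is $z$. By the claim and (G3), its class is $\Delta_{\emptyset*}[z']$, which is a pushforward of $[z]=0$.

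Multiply $Y$ by a projective space and place the summands of $z''$ over distinct rational points. By (G3) the class remains zero, and $z''$ becomes a difference of two closed cycles. The hypothesis applies on an affine bundle with affine total space. Hence $z\in\Rel^G$ by (R3) and (R2).
\end{proof}

\begin{theorem}\label{thm:inj}
The map $\PT\colon\Omega^\fr(X,\xi)\to\sph(X,\xi)$ is injective.
\end{theorem}
\begin{proof}
Let $C_0,C_1$ be closed framed cycles with the same class on a connected affine variety $X$. By (R2) and (R3), we are free to \emph{stabilize}. This means pushing forward along $X\times0\to X\times E^n$ and then pulling back to an affine bundle with affine total space. It adds $\OO^n$ to the type and to the normal bundles.

The derived schemes $C_i$ are affine. So every path in $\K(C_i)$ between vector bundles is homotopic to one given by an isomorphism, after adding a trivial bundle. After stabilizing, we may thus assume that $\xi=V$ is a vector bundle of rank at least $2$, and that the framings are isomorphisms $N_{C_i}\cong V|_{C_i}$.

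Let $I_i$ be the fiber of $\OO(X)\to\OO(C_i)$. The map $\pi_0I_i\to\pi_0N_{C_i}^\vee$ is surjective, so the framing lifts to $V^\vee\to I_i$. This lift is a section $v_i$ of $V$ together with a closed immersion of $C_i$ into its zero locus. The immersion has zero cotangent complex, so it is open. Thus $C_i=Z(v_i)$ as framed cycles, once $v_i$ is restricted to a neighborhood of $C_i$.

Since $[C_0]=[C_1]$, the collapse classes of $v_0$ and $v_1$ agree after smashing with some $\T^n$. Let $t$ be a local parameter at $0\in E$ that matches the trivialization of $T_E$. The equations $(v_i,t_1,\dots,t_n)$ on $X\times E^n$ then have the same collapse class, and their zero loci are $C_i\times0$. We stabilize once more and apply Proposition \ref{prop:trans}(2). Lemma \ref{lem:reduce} finishes the proof.
\end{proof}

\section{Extension of framings across a divisor}\label{sec:4}
This section is devoted to Theorem \ref{thm:ext}. We first construct two kinds of covers, see Lemmas \ref{lem:split} and \ref{lem:root}. They reduce the theorem to the case of a product of projective spaces, which is treated in Proposition \ref{prop:univ}.

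\subsection{Idempotents and covers}
Let $M$ be a derived scheme with an open subscheme $M^\circ$. For $Z\to M$, we write $Z^\circ$ for the preimage of $M^\circ$. Let $\K(M,M^\circ)$ be the fiber of $\K(M)\to\K(M^\circ)$. A framed cycle of type $\kappa\in\K(M,M^\circ)$ restricts to a framed cycle of type $0$ on $M^\circ$.

A vector bundle $F$ with a basis over $M^\circ$ has a class $\{F\}\in\K_0(M,M^\circ)$ lifting $[F]-\operatorname{rk}F$. This class is additive in exact sequences that are compatible with the bases.

A \emph{boundary section} is a section of a line bundle that is invertible on $M^\circ$. We consider boundary sections up to isomorphism of pairs. We say that $h$ \emph{divides} $h'$ if $h'\simeq hh''$ for a boundary section $h''$.

\begin{definition}
Let $h$ be a boundary section of a line bundle $L$. An \emph{$h$-idempotent} on $Z\to M$ is a section $\varepsilon$ of $L|_Z$ together with a homotopy $\varepsilon^2\simeq h\varepsilon$. The \emph{main part} $Z^+=Z^\circ\cap\{\varepsilon\neq0\}$ is open and closed in $Z^\circ$.
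\end{definition}

The section $h$ is itself an $h$-idempotent. The product of an $h$-idempotent and an $h'$-idempotent is an $hh'$-idempotent, and its main part is the intersection of the two main parts. In particular, $h$ can be replaced by any boundary section that it divides without changing $Z^+$.

\begin{theorem}\label{thm:ext}
Let $M$ be a variety with smooth connected divisors $D_1,\dots,D_s$ such that $\sum c_iD_i$ is ample for some $c_i>0$. Let $h$ be the product of their equations, and put $M^\circ=\{h\neq0\}$. For every $\kappa\in\K(M,M^\circ)$ there are finitely many framed cycles $\Gamma_\alpha$ of type $\kappa$ on $M$, equipped with $h$-idempotents, such that
\[\textstyle\sum_\alpha\pm[\Gamma_\alpha^+]=1\quad\text{in }\sph(M^\circ,0).\]
\end{theorem}

In characteristic zero it will be essential that $h$ appears here, and not a power of $h$.

Fix an odd prime $l\neq e$. An \emph{$l$-unit} is an element of $\GW(k)$ whose rank is a power of $l$ and whose signatures are all $\pm1$. We use the same word for its pullback to any derived scheme. If $m$ is a power of $l$, then $\mu_m^r$ has exactly one point over a real closed field. By (G4), its class is therefore an $l$-unit for every framing. The same holds for $Z(x^l)\subset\A^1$, framed by its equation, since it is connected to $Z(x^l-1)$ by the family $Z(x^l-t)$.

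We call a pair $(\kappa,h)$ on $M$ \emph{solvable} if there is a framed cycle $\Gamma$ of type $\kappa$ with an $h$-idempotent such that $[\Gamma^+]$ is an $l$-unit. This property depends only on the class of $\kappa$ in $\K_0(M,M^\circ)$, and it is preserved by pullback.

A \emph{cover} is a projective quasi-smooth morphism $\pi\colon M'\to M$ with a path $T_\pi\simeq0$ over $M'^\circ$, such that $[M'^\circ]\in\sph(M^\circ,0)$ is an $l$-unit. The path lifts $T_\pi$ to a point $\kappa(\pi)\in\K(M',M'^\circ)$. Pushing forward along $\pi$ shows that
\begin{equation}\label{eq:cover}
(\pi^*\kappa+\kappa(\pi),h)\text{ is solvable on }M'\quad\Longrightarrow\quad(\kappa,h)\text{ is solvable on }M.
\end{equation}

\subsection{Flags and roots}
A line bundle $A$ on a derived scheme is \emph{ample} if the scheme is covered by affine nonvanishing loci of sections of powers of $A$. As for ordinary schemes, ampleness is preserved by affine pullback, every vector bundle becomes globally generated after twisting by a sufficiently divisible power of $A$, and $\OO(1)\otimes A^n$ is ample on a projective bundle for large $n$.

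A \emph{chart} on $M$ is a list $f=(f_1,\dots,f_s)$ of sections of line bundles $L_i$ such that $M^\circ=\{f_1\cdots f_s\neq0\}$ and $L^c=\bigotimes L_i^{c_i}$ is ample for some $c$ with positive entries. For $a\in\Z^s$, the bundle $L^a$ has the basis $f^a$ over $M^\circ$. Let $R(f)\subset\K_0(M,M^\circ)$ be the subgroup generated by the classes $\{L^a\}$.

\begin{lemma}\label{lem:split}
Let $f$ be a chart on $M$. Let $F$ be a vector bundle of rank $r$ with sections $\sigma_1,\dots,\sigma_r$ whose determinant is a monomial $f^a$. Then there are a cover $\pi\colon M'\to M$, which is closed in the flag bundle of $F$ and is an isomorphism over $M^\circ$, and sections $f'_t$ of the graded pieces $L'_t$ of the tautological flag, such that:
\begin{enumerate}
\item over $M^\circ$ the flag is spanned by $\sigma_1,\dots,\sigma_r$, and $f'_t$ is the image of $\sigma_t$;
\item $f'_1\cdots f'_r\simeq f^a$;
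\item $(f,f')$ is a chart, and $\kappa(\pi)\in R(f,f')$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $\PP(F)$ put $L'_1=\OO(-1)$, and take the zero locus of the image of $\sigma_1$ in $F/L'_1$. On this locus, $\sigma_1$ lifts to a section $f'_1$ of $L'_1$. Repeat with $F/L'_1$ and the images of $\sigma_2,\dots,\sigma_r$. After $r$ steps we obtain $M'$ satisfying (1) and (2), and
\[T_\pi\simeq\sum_{t<t'}\bigl(L'_{t'}\otimes L_t'^{-1}-L'_{t'}\bigr).\]
Trivialize the right hand side over $M'^\circ$ by the sections $f'_t$. Then $\kappa(\pi)\in R(f,f')$. Over $M^\circ$ the whole construction is pulled back from $\Spec k$, so $[M'^\circ]$ is a constant $\langle\lambda\rangle$.

Some monomial $L'^w$ is relatively ample, so $L'^w\otimes L^{nc}$ is ample for large $n$. Using $\bigotimes L'_t\cong L^a$, we can make the exponents of the $L'_t$ positive. For large $n$ the exponents of the $L_i$ remain positive. Hence $(f,f')$ is a chart.
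\end{proof}

Let $B$ be a product of projective spaces. The zeroth coordinates of the factors form a chart. We denote their product by $h_B$, so that $B^\circ=\{h_B\neq0\}$ is an affine space. Since $\K(B^\circ)\simeq\K(k)$, the group $\K_0(B,B^\circ)$ is the reduced group $\widetilde\K_0(B)$. It is generated by the classes $\{L\}$ of line bundles.

\begin{lemma}\label{lem:root}
Let $f$ be a chart on $M$. There are a product of projective spaces $B$ and an integer $b$ with the following property. For every power $m$ of $l$ there exist a finite flat cover $\pi\colon M'\to M$, a chart $g=(g_1,\dots,g_s)$ on $M'$, and a morphism $\phi\colon M'\to B$ with $\phi^{-1}(B^\circ)=M'^\circ$, such that:
\begin{enumerate}
\item $g_i^m\simeq f_i$ and $\kappa(\pi)\in R(g)$;
\item $R(g)=\phi^*\K_0(B,B^\circ)$, and $\phi^*h_B$ divides $(g_1\cdots g_s)^b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Adjoin $L_0=\OO$ and $f_0=1$ to the chart. Choose $n>0$ such that $L^{nc}$ and all $L^{nc}\otimes L_j$ are globally generated. Put $a_0=(1,nc)\in\Z^{s+1}$. For $1\leq j\leq s$, let $a_j$ be $a_0$ plus the $j$-th unit vector. Then $a_0,\dots,a_s$ is a basis of $\Z^{s+1}$. Extend each $f^{a_j}$ to a generating system of $N+1$ sections of $L^{a_j}$, with $f^{a_j}$ in position zero. This gives $\psi\colon M\to B=(\PP^N)^{s+1}$ with $\psi^{-1}(B^\circ)=M^\circ$.

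Let $M_1\to M$ be the pullback along $\psi$ of the map $B\to B$ that raises all coordinates to the $m$-th power. On $M_1$ we have line bundles $A_j$ with $A_j^m\cong L^{a_j}$. They are generated by sections $y_{j0},\dots,y_{jN}$ with $y_{j0}^m\simeq f^{a_j}$. Since the $a_j$ form a basis, there are line bundles $L'_i$ with compatible isomorphisms $L'^{a_j}\cong A_j$ and $L_i'^m\cong L_i$. Let $M'$ be the zero locus of the sections $g_i^m-f_i$, $0\leq i\leq s$, in the total space of $\bigoplus L'_i$, where the $g_i$ are the fiber coordinates. Then $\pi$ is finite and flat, and the Euler sequences give
\[T_\pi\simeq\sum_j(N+1)(A_j-A_j^m)+\sum_i(L'_i-L_i'^m).\]

Trivialize the right hand side over $M'^\circ$ by monomials in the $g_i$. Over $M^\circ$, the morphism $\pi$ and this trivialization are pulled back along $\psi$ from the same construction on $B^\circ$, with $L_i=\OO$ and $f_i=1$. The class of the latter lies in $\sph(B^\circ,0)=\GW(k)$. Its fiber over $(1,\dots,1)$ is a power of $\mu_m$, so the class is an $l$-unit. Thus $\pi$ is a cover. The section $g_0$ vanishes nowhere and can be omitted from the chart. This proves (1).

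The sections $g^{a_j}$ and $y_{j0}$ of $A_j$ have the same zero set. Hence $(g^{a_j},y_{j1},\dots,y_{jN})$ generate $A_j$, and we let these systems define $\phi$. Then (2) holds, with $b$ the largest entry of $\sum_ja_j$.
\end{proof}

\subsection{The universal case}
\begin{proposition}\label{prop:univ}
Let $B$ be a product of projective spaces. There is an integer $b'$ such that $(\kappa,h_B^{b'})$ is solvable for every $\kappa\in\K(B,B^\circ)$.
\end{proposition}
\begin{proof}
On each factor $\PP^N$, the last $N$ basis vectors give sections of $\OO^{N+1}/\OO(-1)$ whose determinant is the zeroth coordinate. Apply Lemma \ref{lem:split} to these bundles. We obtain $\pi\colon B'\to B$, where $B'$ is closed in a product $\mathrm{Fl}$ of complete flag varieties. Put $R=\widetilde\K_0(\mathrm{Fl})$. The class of $T_\pi+\kappa$ in $\K_0(B')$ is the restriction of some $\rho\in R$.

Let $\Lambda_+\subset\operatorname{Pic}(\mathrm{Fl})$ be the monoid generated by the bundles $L'_t$ of the lemma. It generates the Picard group. On $B'$, every $L\in\Lambda_+$ has a boundary section $\mu_L$ that divides a power of $h_B$. We make two observations about $R$.

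(1) \emph{Every element of $R$ is a sum of classes $[L]-1$ of line bundles, with nonnegative coefficients.} Call $L$ complemented if $[L]+\sum[L_i]\in\Z$ for some line bundles $L_i$. The graded pieces of the complete flags in the trivial bundles are complemented. Multiplying and dualizing such relations shows that every line bundle on $\mathrm{Fl}$ is complemented. Since line bundles generate $\K_0(\mathrm{Fl})$ additively, (1) follows.

(2) \emph{The classes $[L^n]-[L]$ with $L\in\Lambda_+$ and $n\geq2$ generate the group $R$.} The relation $(1-[L])^n=0$, valid for large $n$, expresses $1$ as an integral combination of positive powers of $[L]$ whose coefficients sum to $1$. So the subgroup in question contains $[L]-1$ for all $L\in\Lambda_+$. These classes generate $R$, because $[L^{-1}]$ is a polynomial in $[L]$.

The eigenvalues of the Adams operation $\psi^l$ on $R\otimes\mathbb Q$ are positive powers of $l$. Hence $(\psi^l-1)R$ has finite index in $R$. A submonoid of a finite group is a subgroup. So by (2), each coset contains a sum $\sum_j([L_j^{n_j}]-[L_j])$ with $L_j\in\Lambda_+$ and $n_j\geq2$. Fix one such sum for each coset, and choose $b'$ so that each of the finitely many sections $\prod_j\mu_{L_j}^{n_j-1}$ divides $h_B^{b'}$. By (1) we can write
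\[\rho=\sum_i\bigl([A_i^l]-[A_i]\bigr)+\sum_j\bigl([L_j^{n_j}]-[L_j]\bigr),\]
where the $A_i$ are line bundles and the second sum is one of the fixed ones.

Consider the total space of $\bigoplus A_i\oplus\bigoplus L_j$ over $B'$, with fiber coordinates $x_i$ and $v_j$. Put $\varepsilon_j=\mu_{L_j}^{n_j-1}-v_j^{n_j-1}$, and let $\Gamma$ be defined by
\[x_i^l=0,\qquad v_j\varepsilon_j=0.\]
It is finite over $B'$, and $T_{\Gamma/B'}$ is the pullback of $\sum(A_i-A_i^l)+\sum(L_j-L_j^{n_j})$, which has class $-\rho$. A choice of path in $\K(B')$ therefore makes $\Gamma$ a framed cycle of type $\kappa$ on $B$.

On $\Gamma$ we have $\varepsilon_j^2-\mu_{L_j}^{n_j-1}\varepsilon_j=-v_j^{n_j-1}\varepsilon_j\simeq0$. Hence a multiple of $\prod\varepsilon_j$ is an $h_B^{b'}$-idempotent, whose main part is given by $v_j=0$ and $x_i^l=0$ over $B^\circ$. Since $\K_1(B^\circ)=k^\times$, the class $[\Gamma^+]$ is $\langle\lambda\rangle$ times a power of $[Z(x^l)]$. This is an $l$-unit.
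\end{proof}

\subsection{Proof of Theorem \ref{thm:ext}}
We first show that $(\kappa,h)$ is solvable. The equations $f_i$ of the $D_i$ form a chart. By localization and d\'evissage, $\K_0(M,M^\circ)$ is generated by classes of vector bundles on the $D_i$. Hence
\[\kappa=\sum_\alpha\pm[V_\alpha\otimes L^{-nc}]\]
for some $n$, where $V_\alpha$ is a globally generated bundle of rank $r_\alpha$ on a component $D_{i(\alpha)}$.

\emph{Step 1.} Apply Lemma \ref{lem:root} with $m>\sum r_\alpha$. The cover $M'$ is flat over $M$, so it is an ordinary scheme and the $g_i$ are nonzerodivisors. Let $V'_\alpha$ be the pullback of $V_\alpha$ to $\{g_{i(\alpha)}=0\}$. The sheaf $\pi^*V_\alpha$ is filtered by the powers of $g_{i(\alpha)}$, and the graded pieces are twists of $V'_\alpha$ by monomial line bundles.

Choose a surjection $\OO_{M'}^{n_\alpha}\to V'_\alpha$. Its kernel is a vector bundle $F_\alpha^\vee$, and the dual map $\OO^{n_\alpha}\to F_\alpha$ has determinant $g_{i(\alpha)}^{r_\alpha}$. For a monomial line bundle $A$ we have
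\[[V'_\alpha\otimes A]=n_\alpha\{A\}-\{F_\alpha^\vee\otimes A\}.\]
Thus $\pi^*\kappa+\kappa(\pi)$ lies in the subgroup generated by $R(g)$ and the classes $\{F_\alpha^\vee\otimes A\}$.

\emph{Step 2.} Apply Lemma \ref{lem:split} to each $F_\alpha$ in turn. We obtain a cover $M''\to M$ with a chart $f''$. By additivity, the classes $\{F_\alpha^\vee\otimes A\}$ pull back into $R(f'')$. So the class $\kappa''$ on $M''$ prescribed by \eqref{eq:cover} lies in $R(f'')$. The product of the entries of $f''$ is $\prod_ig_i\cdot\prod_\alpha g_{i(\alpha)}^{r_\alpha}$. By the choice of $m$, it divides $h\simeq\prod_ig_i^m$.

\emph{Step 3.} Lemma \ref{lem:root}, applied to $f''$, provides $B$ and $b$. Proposition \ref{prop:univ} then provides $b'$. Take the cover of Lemma \ref{lem:root} for a power $m'\geq bb'$ of $l$. On this cover, the class prescribed by \eqref{eq:cover} is pulled back along $\phi$ from $\K_0(B,B^\circ)$. Moreover, $\phi^*h_B^{b'}$ divides the product of the entries of $f''$, hence it divides $h$. By Proposition \ref{prop:univ} and \eqref{eq:cover}, the pair $(\kappa,h)$ is solvable on $M$.

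Now carry this out for two different primes $l$ and $l'$. Every prime ideal of $\GW(k)$ contains the kernel of the rank or of a signature \cite[Chapter II]{Sch}. Hence an $l$-unit and an $l'$-unit generate the unit ideal. Multiplication by $\langle\lambda\rangle$ is realized by changing the framing by $\lambda\in\K_1(k)$, and these forms generate $\GW(k)$ additively. The theorem follows.\qed

\section{Descent from an affine bundle}\label{sec:5}
In this section we prove surjectivity in the framed case, see Theorem \ref{thm:surj}. We construct an affine bundle with a compactly supported class $c$, and we show that integration against $c$ can be carried out on cycles, see Proposition \ref{prop:swap}. Until the last paragraph, $k$ is assumed infinite.

\subsection{A family of rulings}
Fix integers $N\geq1$ and $m\geq2N$. Put $d=2N-1$ and
\[\QQ=\{x_0y_0+\dots+x_dy_d=0\}\subset\PP^{2d+1},\qquad h=y_0-x_0,\qquad\tau=N(\OO(m)-\OO(-m))\in\K(\PP^N).\]

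\begin{lemma}\label{lem:family}
There is a totally isotropic subbundle $F\subset\OO^{2d+2}$ of rank $d+1$ on $\PP^N$ such that $\PP(F)\to\QQ$ is finite, the fiber of $F$ over $o$ is $\{y=0\}$, and $[F]=d+1-[\tau]$.
\end{lemma}
\begin{proof}
Let $\Phi\colon\OO(-m)^N\to\OO^{2N}$ be a general matrix of forms of degree $m$. The $2N\times N$ matrices of rank less than $N$ have codimension $N+1$, so $\Phi$ is the inclusion of a subbundle $F_0$. Put $F=F_0\oplus F_0^\perp$, where $F_0^\perp$ is the annihilator in the dual trivial bundle. It is isotropic and has the stated class.

The fiber of $\PP(F)\to\QQ$ over $(x:y)$ consists of the points of $\PP^N$ at which $x\in F_0$ and $y\Phi=0$. If $x\neq0$, then $\OO(-m)^N$ has a nowhere vanishing section on this fiber, so the fiber is finite.

It remains to show that $y\Phi$ has finitely many zeros for every $y\neq0$. If $N$ forms on $\PP^N$ have infinitely many common zeros, then one of them vanishes on a positive-dimensional component of the zero set of the preceding ones. This imposes at least $m+1$ linear conditions on that form. As $y$ varies in $\PP^{2N-1}$, the bad matrices $\Phi$ have codimension at least $m+1-(2N-1)>0$.

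Finally, by Witt's theorem a constant isometry moves the fiber over $o$ to $\{y=0\}$.
\end{proof}

Let $p\colon P=\PP(F)\to\PP^N$ be the projection. The quadric $\QQ\cap\{h=0\}$ contains no linear space of dimension $d$. So $h$ cuts out a relative hyperplane in $P$, and $P^\circ=\{h\neq0\}$ is a torsor under the kernel of $h\colon F\to\OO$. For a variety $X\to\PP^N$, we write $P_X$ and $P_X^\circ$ for the base changes. If $X\to\PP^N$ is affine, then $P_X\to\QQ$ is affine. In that case $P_X^\circ$ is affine and the divisor of $h$ is ample on $P_X$.

Fix a power $q$ of $e$, so that $q=1$ in characteristic zero. Let $\varphi\colon P\to\QQ$ be the map of the lemma followed by raising all coordinates to the $q$-th power. Then $\varphi^*h=h^q$.

\subsection{The compactly supported class}
The linear space $\Pi=\{x=0\}\subset\QQ$ has normal bundle $\ker(\OO(1)^{d+1}\to\OO(2))$. It is thus a framed cycle of type $\nu=(d+1)\OO(1)-\OO(2)$ on $\QQ$.

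Let $\QQ_2=\{\varepsilon^2=h\varepsilon\}$ in the total space of $\OO(1)$ over $\QQ$. This is the union of two copies of $\QQ$ glued along $\{h=0\}$. Besides the projection $\pi\colon\QQ_2\to\QQ$, there is a morphism
\[\pi'\colon\QQ_2\to\QQ,\qquad(x,y,\varepsilon)\mapsto(x_0+\varepsilon:x_1:\dots:x_d:y_0-\varepsilon:y_1:\dots:y_d).\]
It is well defined because $(x_0+\varepsilon)(y_0-\varepsilon)=x_0y_0$ on $\QQ_2$. On the sheet $\varepsilon=0$ it equals $\pi$, and on the sheet $\varepsilon=h$ it exchanges $x_0$ and $y_0$. We have $\pi'^*\OO(1)=\pi^*\OO(1)$, so we can form the class
\[c_2=\pi^*[\Pi]-\pi'^*[\Pi]\in\sph(\QQ_2,\nu).\]
It vanishes on the sheet $\varepsilon=0$, whose complement maps isomorphically onto $\{h\neq0\}\subset\QQ$. Write $j$ for the inclusion of $\{h\neq0\}$ and for its base changes. Localization gives a cofiber sequence $j_!\sph\to\pi_*\sph\to\sph$ in $\SH(\QQ)$, which is split by the unit. Hence $c_2$ lifts uniquely to a map $\sph\to j_!\Th(\nu)$.

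For $\zeta\in\K(P_X^\circ)$ put $\sph_c(P_X^\circ,\zeta)=[\sph,j_!\Th(\zeta)]_{\SH(P_X)}$. These groups form a module over the groups $\sph(P_X^\circ,-)$. Forgetting supports and applying $p_*$ defines
\[p_!\colon\sph_c(P_X^\circ,T_p+\xi)\to\sph(X,\xi).\]
Over $P^\circ$, both $\varphi^*\nu$ and $T_p+\tau$ have class $d$. We fix a path between them. Pulling back the lift of $c_2$ along $\varphi$, we obtain
\[c\in\sph_c(P^\circ,T_p+\tau),\qquad u=p_!(c)\in\sph(\PP^N,\tau).\]
By base change and the projection formula,
\begin{equation}\label{eq:proj}
p_!(c\cdot p^*a)=u\cdot a\qquad\text{for }a\in\sph(X,\xi).
\end{equation}

\begin{lemma}\label{lem:unit}
The restriction $u|_o$ is a unit of $\GW(k)[1/e]$.
\end{lemma}
\begin{proof}
The fiber $P_o$ is $\{y=0\}$. On $P_o\times_\QQ\QQ_2$, the preimage of $\Pi$ under $\pi$ is empty. The preimage under $\pi'$ is the subscheme $\{x_1^q=\dots=x_d^q=0\}$ of the open sheet $\{\varepsilon\neq0\}$. The class of this subscheme lifts to $\sph_c$, and the lift is unique. So $-u|_o$ is the class of this finite $k$-scheme with some framing.

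In characteristic zero this is a rank one form. Otherwise it has rank $q^d$, as one sees by deforming $x^q$ to a separable polynomial. In positive characteristic the kernel of the rank is nil, so the class is a unit after inverting $e$.
\end{proof}

Given $\xi\in\K(X)$, define $\zeta\in\K(P_X)$ by $\varphi^*\nu+\zeta\simeq T_p+\tau+\xi$. The path fixed above induces a path $\zeta\simeq\xi$ over $P_X^\circ$.

\begin{proposition}\label{prop:swap}
Let $g\colon Z\to P_X$ be a framed cycle of type $\zeta$ with an $h^q$-idempotent. Then the class $p_!(c\cdot[Z^+])\in\sph(X,\tau+\xi)$ is geometric.
\end{proposition}
\begin{proof}
The idempotent is a lift of $g$ to $P_X\times_\QQ\QQ_2$. Let $g_2\colon Z\to\QQ_2$ be the resulting map. Then $g_2^*c_2$ is the difference of the classes of the two preimages of $\Pi$, under $\pi g_2$ and under $\pi'g_2$. Both are framed cycles on $Z$. Hence $p_*g_*(g_2^*c_2)$ is geometric.

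Consider the composite
\[\theta\colon j_!\sph\to\pi_*\sph\to g_*\sph_Z\to\Th(\zeta)\]
in $\SH(P_X)$, where the second map is induced by the lift and the third is the trace. By the definition of $c$, we have $g_*(g_2^*c_2)=\theta\circ c$. A map out of $j_!\sph$ is determined by its restriction to $P_X^\circ$. There the double is the disjoint union of its two sheets, $j_!\sph\to\pi_*\sph$ is the inclusion of the summand $\{\varepsilon\neq0\}$, and the preimage of this sheet is $Z^+$. So $\theta$ restricts to $[Z^+]$. It follows that $p_*g_*(g_2^*c_2)=p_!(c\cdot[Z^+])$.
\end{proof}

\begin{corollary}\label{cor:desc}
Suppose that $X\to\PP^N$ is affine, and let $a\in\sph(X,\xi)$. Let $M\to P_X$ be a composite of blow-ups in smooth centers outside $P_X^\circ$, such that the complement of $M^\circ=P_X^\circ$ is a strict normal crossing divisor. Let $\xi'\in\K(M)$ be equipped with a path $\xi'\simeq\xi$ over $M^\circ$. Assume that
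\[\textstyle p^*a=\sum_\beta\pm[C_\beta^+]\quad\text{on }M^\circ,\]
where the $C_\beta$ are framed cycles of type $\xi'$ on $M$ with $h^{q-1}$-idempotents. Then $u\cdot a$ is geometric.
\end{corollary}
\begin{proof}
The boundary of $M$ supports an ample divisor with positive coefficients, because this holds for $P_X$ and is preserved by each blow-up. The reduced equation of the boundary divides $h$. Apply Theorem \ref{thm:ext} to $\kappa=\zeta+T_{M/P_X}-\xi'$, trivialized over $M^\circ$ by the given paths.

The products $C_\beta\times_M\Gamma_\alpha$ are framed cycles of type $\zeta$ on $P_X$ with $h^q$-idempotents. The signed sum of the classes of their main parts is $p^*a$. Now use Proposition \ref{prop:swap} and \eqref{eq:proj}.
\end{proof}

Taking $X=\PP^N$, $a=1$ and $C=M=P$, we see in particular that $u$ is geometric.

\subsection{Surjectivity}
\begin{theorem}\label{thm:surj}
Let $k$ be any field and $X$ a variety. After inverting $e$, every class in $\sph(X,\xi)$ is geometric.
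\end{theorem}
\begin{proof}
We invert $e$ throughout, and we first assume that $k$ is infinite. We may assume that $X$ is connected.

A class $a\in\sph(X,\xi)$ is the stabilization of a pointed map $\T^n\to\Th(V)$ over $X$, where $V\simeq\xi+n$ is a vector bundle of rank at least $2$. Let $i\colon X\to X\times E^n$ be the zero section. By (G2), $i_*a$ is the stabilization of the composite of this map with the collapse $X\times E^n\to\T^n$. Since $a=\mathrm{pr}_*i_*a$, we may assume that $\xi=V$ and that $a$ comes from a morphism $X\to\Th(V)$ in $\mathbf H(X)$.

Choose an affine morphism $X\to\PP^N$, using sections of an ample line bundle with affine nonvanishing loci. Choose $m\geq2N$. If $e>1$, we require in addition that $[\tau]\in(\psi^e-1)\widetilde\K_0(\PP^N)$. This subgroup has finite index, so the requirement holds for all sufficiently divisible $m$. By Proposition \ref{prop:trans}(1), on $P_X^\circ$ the class $p^*a$ comes from a section $s=(v,y,z)$ of $Q(V)$.

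We claim that there is $\bar u\in\sph(\PP^N,-\tau)$ such that $\bar u|_o$ is a unit and both $u\bar u$ and $u\bar ua$ are geometric.

\emph{Characteristic zero.} The surjection $\OO^{N+1}\to p^*\OO(1)$ splits over the affine variety $P^\circ$. Dualizing a splitting gives a morphism $\iota\colon P^\circ\to\PP^N$ with $\iota^*\OO(1)\cong p^*\OO(-1)$, and hence $\iota^*\tau\simeq-p^*\tau$. After a linear change of coordinates, $\iota$ sends a rational point of the fiber over $o$ to $o$. Define $\bar u$ by $p^*\bar u=\iota^*u$. Then $\bar u|_o$ is a unit by Lemma \ref{lem:unit}.

Let $\bar Q(V)=\{y(v)=z(t-z)\}$ be the projective closure of $Q(V)$ over $X$. Its subvariety $\{v=0,\,z=0\}$ is a framed cycle of type $V(1)+\OO(1)-\OO(2)$. Up to the constant $\langle\pm1\rangle$, its class pulls back along $s$ to $p^*a$. Since $u$ is geometric, $p^*(\bar ua)$ is therefore the pullback of a geometric class along
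\[(s,\iota)\colon P_X^\circ\to\bar Q(V)\times\PP^N.\]
The target is projective over $X$. By Hironaka's theorem \cite{Hir}, this morphism extends to some $M$ as in Corollary \ref{cor:desc}. Pull the cycles back to $M$ and give them the idempotent $1$. The corollary shows that $u\bar ua$ is geometric. The same argument with $\iota$ alone applies to $u\bar u$.

\emph{Positive characteristic.} Choose $b$ such that $h^bv$, $h^by$ and $\varepsilon=h^b(1-z)$ extend to $P_X$. Then choose $q>b$. We have
\[\varepsilon(h^b-\varepsilon)=(h^by)(h^bv).\]
So $\varepsilon$ is an $h^b$-idempotent on the zero locus $C$ of $h^bv$. This is a framed cycle of type $V\otimes\OO_{P}(b)$ on $P_X$, and $[C^+]=p^*a$. By Corollary \ref{cor:desc} with $M=P_X$, the class $ua$ is geometric.

By the choice of $m$, we have $-[\tau]=[\mathrm{Fr}^*V']-[V']$ for some vector bundle $V'$ on $\PP^N$. The zero locus of the relative Frobenius $V'\to\mathrm{Fr}^*V'$ is then a finite framed cycle of type $-\tau$. Let $\bar u$ be its class. The rank of $\bar u|_o$ is a power of $e$, so it is a unit. This proves the claim.

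Put $w=u\bar u\in\sph(\PP^N,0)$. The constant $w_0=w|_o$ is a unit by Lemma \ref{lem:unit}. The class $w-w_0$ vanishes on each of the $N+1$ standard charts, so $(w-w_0)^{N+1}=0$. Hence $w$ is invertible, and $w^{-1}$ is a polynomial in $w$ over $\GW(k)[1/e]$. It follows that $w^{-1}$ is geometric, and so is $a=w^{-1}\cdot wa$.

Finally, let $k$ be finite and let $l$ be a prime. The class $a$ becomes geometric over the $\Z_l$-extension of $k$. By continuity, it becomes geometric over a finite subextension $k'$. Pushing forward shows that $\mathrm{Tr}_{k'/k}\langle1\rangle\cdot a$ is geometric. For two different primes $l$, these trace forms have coprime ranks and thus generate the unit ideal. Hence $a$ is geometric.
\end{proof}

\section{Calabi--Yau cycles and the stable stems}\label{sec:6}
In this section we complete the proof of Theorem \ref{thm:A}, see Theorem \ref{thm:SL}. We then compare framed cobordism over $\C$ with its topological counterpart.

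\subsection{The spectra $\MSL$ and $\MGL$}
Let $\Gr$ be the Grassmannian of $r$-planes in $k^{2r}$, with tautological bundle $\gamma$. For $G=\GL$, put $Y=\Gr$ and $\beta=\gamma-r$. For $G=\SL$, let $Y\to\Gr$ be the torsor of trivializations of $\det\gamma$, and put $\beta=\gamma-\det\gamma-(r-1)$. This choice reflects the splitting $\K\simeq\K^{\SL}\times\operatorname{Pic}$ of \cite[\S3]{Zol}.

In both cases $\MG=\operatorname{colim}_r\Th_Y(\gamma-r)$. The point $\beta\in\K(\Gr)$ has rank zero, and its determinant is canonically trivial if $G=\SL$. On $Y$ we have $\beta\simeq\gamma-r$, compatibly with these trivializations. The Thom classes therefore give a factorization
\begin{equation}\label{eq:factor}
\Th_Y(\gamma-r)\to\Th_\Gr(\beta)\to\MG
\end{equation}
of the canonical map through the Thom spectrum of a projective variety.

\begin{theorem}\label{thm:SL}
For $G=\SL$ and $G=\GL$, the map $\PT\colon\Omega^G(X,\xi)\to\MG(X,\xi)$ is injective, and it is surjective after inverting $e$.
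\end{theorem}
\begin{proof}
A framed cycle $Z$ of type $\xi+\beta+T_\Gr$ on $X\times\Gr$ satisfies $T_{Z/X}+\xi\simeq-\beta$. It is thus a $G$-cycle of type $\xi$ on $X$. Its class in $\MG(X,\xi)$ is the image of its framed class under
\[\sph(X\times\Gr,\xi+\beta+T_\Gr)\cong\Th_\Gr(\beta)(X,\xi)\to\MG(X,\xi),\]
where the isomorphism is (G3). By \eqref{eq:factor} and compactness, every element of $\MG(X,\xi)$ lies in the image of this map for some $r$. So surjectivity follows from Theorem \ref{thm:surj}.

For injectivity we use Lemma \ref{lem:reduce}. Let $f_i\colon C_i\to X$, $i=0,1$, be closed $G$-cycles with the same class on an affine variety. Since $C_i$ is affine, for large $r$ there is a path $-(T_{f_i}+\xi)\simeq F_i-r$, where $F_i$ is a rank $r$ summand of $\OO^{2r}$. If $G=\SL$, this path trivializes $\det F_i$. We obtain morphisms $g_i\colon C_i\to Y$ and classes
\[f_{i*}(g_i^*t_Y)\in\Th_Y(\gamma-r)(X,\xi)\]
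that lift $[C_i]$. After increasing $r$, these two classes are equal.

By \eqref{eq:factor} and (G3), the framed cycles $C_i\to X\times\Gr$ then have the same class. Their difference lies in $\Rel^\fr$ by Theorem \ref{thm:inj}. By the minimality in Definition \ref{def:omega}, forgetting the framing maps $\Rel^\fr$ into $\Rel^G$. For $G$-cycles the summand $\beta$ can be dropped from the type. Hence (R2) gives $C_0-C_1\in\Rel^G(X,\xi)$.
\end{proof}

\subsection{The classical stable stems}
\begin{theorem}\label{thm:stems}
For $n\geq0$, the composite $\Omega_n^\fr(\C)\to\pi_{2n,n}(\sph)\to\pi^s_{2n}$ of $\PT$ and the Betti realization is an isomorphism. For $n>0$, every element is the class of a single framed projective derived scheme.
\end{theorem}
\begin{proof}
The first map is bijective by Theorem \ref{thm:A}. For $n=0$ the second map is $\GW(\C)\cong\Z$, so let $n>0$. Then $A=\pi_{2n,n}(\sph)$ is torsion, because the rational sphere over $\C$ represents rational motivic cohomology \cite[\S16.2]{CD}.

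Let $l$ be any prime. Betti realization identifies $\pi_{i,j}(\sph^\wedge_l)$ with $\pi_i^s\otimes\Z_l$ for $i\geq2j$. Indeed, on these groups it is given by inverting the motivic Bott element in $\pi_{0,-1}(\sph^\wedge_l)$, and the homotopy groups of the cofiber of this element vanish for $i>2j$ \cite{GI,GWX}. In particular, $\pi_{2n,n}(\sph_l^\wedge)$ and $\pi_{2n+1,n}(\sph_l^\wedge)$ are finite.

Consider the exact sequences
\[0\to\operatorname{Ext}(\Z/l^\infty,\pi_{i,n}(\sph))\to\pi_{i,n}(\sph_l^\wedge)\to\operatorname{Hom}(\Z/l^\infty,\pi_{i-1,n}(\sph))\to0.\]
The right hand terms are torsion free, so they vanish for $i=2n$ and $i=2n+1$. Thus the $l$-primary part $A_{(l)}$ has no nonzero divisible subgroup, and it embeds into $\operatorname{Ext}(\Z/l^\infty,A)\cong\pi^s_{2n}\otimes\Z_l$. The cokernel of this embedding is a finite $l$-group and a $\Z[1/l]$-module, so it is zero. Hence $A\cong\pi^s_{2n}$.

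This group is finite, so the submonoid formed by the classes of actual cycles is the whole group.
\end{proof}

\begin{thebibliography}{EHK+21}
\bibitem[Ada63]{Adams} J. F. Adams, \emph{On the groups $J(X)$. I}, Topology 2 (1963).
\bibitem[Ann21]{Ann} T. Annala, \emph{Bivariant derived algebraic cobordism}, J. Algebraic Geom. 30 (2021).
\bibitem[Aso22]{Asok} A. Asok, \emph{Affine representability of quadrics revisited}, J. Algebra 608 (2022).
\bibitem[ADF17]{ADF} A. Asok, B. Doran, J. Fasel, \emph{Smooth models of motivic spheres and the clutching construction}, Int. Math. Res. Not. (2017).
\bibitem[AF22]{AF} A. Asok, J. Fasel, \emph{Euler class groups and motivic stable cohomotopy}, J. Eur. Math. Soc. 24 (2022).
\bibitem[AHW18]{AHW2} A. Asok, M. Hoyois, M. Wendt, \emph{Affine representability results in $\A^1$-homotopy theory II: principal bundles and homogeneous spaces}, Geom. Topol. 22 (2018).
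\bibitem[AHW20]{AHW3} A. Asok, M. Hoyois, M. Wendt, \emph{Affine representability results in $\A^1$-homotopy theory III: finite fields and complements}, Algebr. Geom. 7 (2020).
\bibitem[Ayo07]{Ayoub} J. Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique}, Ast\'erisque 314--315 (2007).
\bibitem[BH26]{BHop} T. Bachmann, M. J. Hopkins, \emph{Motivic Eilenberg--Mac Lane spaces at the characteristic}, arXiv:2611.02320.
\bibitem[BH21]{BH} T. Bachmann, M. Hoyois, \emph{Norms in motivic homotopy theory}, Ast\'erisque 425 (2021).
\bibitem[BG71]{BG} S. Bloch, D. Gieseker, \emph{The positivity of the Chern classes of an ample vector bundle}, Invent. Math. 12 (1971).
\bibitem[CD19]{CD} D.-C. Cisinski, F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.
\bibitem[DJK21]{DJK} F. D\'eglise, F. Jin, A. A. Khan, \emph{Fundamental classes in motivic homotopy theory}, J. Eur. Math. Soc. 23 (2021).
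\bibitem[EHK+20]{EHK3} E. Elmanto, M. Hoyois, A. A. Khan, V. Sosnilo, M. Yakerson, \emph{Modules over algebraic cobordism}, Forum Math. Pi 8 (2020).
\bibitem[EHK+21]{EHK1} E. Elmanto, M. Hoyois, A. A. Khan, V. Sosnilo, M. Yakerson, \emph{Motivic infinite loop spaces}, Camb. J. Math. 9 (2021).
\bibitem[GP21]{GP} G. Garkusha, I. Panin, \emph{Framed motives of algebraic varieties (after V. Voevodsky)}, J. Amer. Math. Soc. 34 (2021).
\bibitem[GI17]{GI} B. Gheorghe, D. C. Isaksen, \emph{The structure of motivic homotopy groups}, Bol. Soc. Mat. Mex. 23 (2017).
\bibitem[GWX21]{GWX} B. Gheorghe, G. Wang, Z. Xu, \emph{The special fiber of the motivic deformation of the stable homotopy category is algebraic}, Acta Math. 226 (2021).
\bibitem[GS95]{GS} B. Gross, C. Schoen, \emph{The modified diagonal cycle on the triple product of a pointed curve}, Ann. Inst. Fourier 45 (1995).
\bibitem[Hir64]{Hir} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. 79 (1964).
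\bibitem[Hoy14]{Hoy14} M. Hoyois, \emph{A quadratic refinement of the Grothendieck--Lefschetz--Verdier trace formula}, Algebr. Geom. Topol. 14 (2014).
\bibitem[Hoy15]{Hoy15} M. Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. 702 (2015).
\bibitem[Kha19]{Khan} A. A. Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.
\bibitem[Lev09]{Lev} M. Levine, \emph{Comparison of cobordism theories}, J. Algebra 322 (2009).
\bibitem[LM07]{LM} M. Levine, F. Morel, \emph{Algebraic cobordism}, Springer, 2007.
\bibitem[LYZ21]{LYZ} M. Levine, Y. Yang, G. Zhao, \emph{Algebraic elliptic cohomology and flops II: SL-cobordism}, Adv. Math. 384 (2021).
\bibitem[LS16]{LS} P. Lowrey, T. Sch\"urg, \emph{Derived algebraic cobordism}, J. Inst. Math. Jussieu 15 (2016).
\bibitem[Mor12]{Mor} F. Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.
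\bibitem[NRZ26]{NRZ} A. Nandy, O. R\"ondigs, E. Zolotarev, \emph{Slices of the special linear algebraic cobordism spectrum}, arXiv:2606.05020.
\bibitem[NZ26]{NZ} A. Nandy, E. Zolotarev, \emph{On the metalinear algebraic cobordism spectrum}, arXiv:2606.12001.
\bibitem[PW23]{PW} I. Panin, C. Walter, \emph{On the algebraic cobordism spectra MSL and MSp}, St. Petersburg Math. J. 34 (2023).
\bibitem[Pon55]{Pon} L. S. Pontryagin, \emph{Smooth manifolds and their applications in homotopy theory}, Trudy Mat. Inst. Steklov 45 (1955).
\bibitem[Qui68]{Qui} D. Quillen, \emph{Some remarks on \'etale homotopy theory and a conjecture of Adams}, Topology 7 (1968).
\bibitem[Ray86]{Ray} N. Ray, \emph{On a construction in bordism theory}, Proc. Edinburgh Math. Soc. 29 (1986).
\bibitem[Sch85]{Sch} W. Scharlau, \emph{Quadratic and Hermitian forms}, Springer, 1985.
\bibitem[Tho54]{Thom} R. Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. 28 (1954).
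\bibitem[TT90]{TT} R. W. Thomason, T. Trobaugh, \emph{Higher algebraic K-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser, 1990.
\bibitem[Zol24]{Zol} E. Zolotarev, \emph{The geometric diagonal of the special linear algebraic cobordism}, arXiv preprint, September 2024.
\end{thebibliography}
\end{document}
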